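# Hilbertian PI spaces with no Hilbertian tangents

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct a geodesic PI space homeomorphic to $\mathbb R^n$ that has analytic dimension one, and hence is infinitesimally Hilbertian, although its tangent at every point is a fixed non-Euclidean normed space. This answers a question of Lučić, Pasqualetto and Rajala and a question of Kleiner and Schioppa. Under the $(1,1)$-Poincaré inequality, we determine exactly which normed spaces occur. We also give an Ahlfors $2$-regular, infinitesimally Hilbertian PI space none of whose tangents is infinitesimally Hilbertian.

## 1. Introduction

Write $\langle u\rangle_B$ for the average of $u$ over $B$, and $\operatorname{Lip}u$ for its pointwise upper Lipschitz constant. A *$p$-PI space* is a complete metric space with more than one point, carrying a doubling measure, such that
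$$\big\langle|u-\langle u\rangle_B|\big\rangle_B\le Cr\,\big\langle(\operatorname{Lip}u)^p\big\rangle_{\lambda B}^{1/p}$$
for all Lipschitz $u$ and all balls $B$ of radius $r$. The case $p=1$ is the strongest. A space is *infinitesimally Hilbertian* if $W^{1,2}$ is a Hilbert space. Tangents are pointed measured Gromov–Hausdorff (pmGH) tangents, and normed spaces carry normalised Haar measure. The *analytic dimension* is the dimension of Cheeger's charts.

### Previous results

Lučić, Pasqualetto and Rajala [LPR] constructed two infinitesimally Hilbertian spaces with tangents that are not infinitesimally Hilbertian.

- In their Theorem 1.1 the tangent is unique and non-Hilbertian almost everywhere, but there is no Poincaré inequality.
- In their Theorem 1.2 the space is PI, but the non-Hilbertian tangent occurs at one point. A remark extends this to closed null sets.

They proved that in a rectifiable, infinitesimally Hilbertian $2$-PI space the exceptional set is null (Theorem 1.4), and asked whether rectifiability can be dropped (Question 1.5). Earlier, Schioppa [S, Introduction] had announced PI spaces of analytic dimension one that have, at generic points, some tangents bi-Lipschitz to $\mathbb R^2$. I know of no published proof, and the announcement does not address Hilbertianity or uniqueness.

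Kleiner and Schioppa [KS] constructed PI spaces of analytic dimension one and arbitrary topological dimension. They asked whether such a space can be homeomorphic to $\mathbb R^n$, together with all limits of its rescalings [KS, Question 1.3]. Even without the condition on rescalings, this is listed as open in [EM, Question 1.1], including for $n=2,3$. Eriksson-Bique and Le Donne [EL] recently constructed new PI structures on $\mathbb R^n$, $n\ge3$, of analytic dimension two.

### New results

A *facet* of an $n$-dimensional convex body is a face of dimension $n-1$. For example, the unit ball of every polyhedral norm has one.

**Theorem A.** *Let $E$ be a normed space of dimension $n\ge2$ whose unit ball has a facet. There are a geodesic metric $d$ on $\mathbb R^n$, inducing the usual topology, and a measure $\mu$ such that $X=(\mathbb R^n,d,\mu)$ has the following properties.*

1. *$X$ is a $1$-PI space.*
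2. *$X$ has analytic dimension one. In particular, it is infinitesimally Hilbertian.*
3. *As $r\to0$, the spaces $(\mathbb R^n,d/r,\mu/\mu(B(x,r)),x)$ converge to $E$, uniformly in $x$. Thus at every point the tangent is unique and is not infinitesimally Hilbertian.*
4. *Every pointed Gromov–Hausdorff limit of pointed rescalings of $X$ is homeomorphic to $\mathbb R^n$.*

This answers the question of [LPR] negatively and the above question of [KS] positively. The facet hypothesis is sharp.

**Theorem B.** *Let $(U,t)$ be a one-dimensional chart in a $p$-PI space. For almost every $x\in U$, every normed space $E$ of dimension at least two that is a tangent at $x$ satisfies the following. If $p=1$, its unit ball has a facet. If $p\le2$, it is not Euclidean.*

Say that $E$ *occurs* in $X$ if it is a tangent at every point of a non-null set.

**Corollary C.**

(a) *A normed space of finite dimension at least two occurs in some $1$-PI space of analytic dimension one if and only if its unit ball has a facet.*

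(b) *A normed plane occurs in some infinitesimally Hilbertian $1$-PI space if and only if it is Euclidean or not strictly convex.*

The spaces in Theorem A cannot be Ahlfors regular. Otherwise Bate's theorem [B] would make them rectifiable, contradicting [LPR, Theorem 1.4]. Nevertheless, Ahlfors regularity does not restore a positive answer.

**Theorem D.** *There is a compact, geodesic, Ahlfors $2$-regular, infinitesimally Hilbertian $1$-PI space such that no tangent at any point is infinitesimally Hilbertian.*

The proof of Theorem A uses a sequence of weighted Finsler structures in which a facet of the unit ball slowly shrinks to a point. The vector fields that prove the Poincaré inequality are corrected at each step, with summable increases in their speed. The corrections are localised plane waves, as in convex integration; see for example [DS]. Distances are controlled by a null network of paths, as in [LPR, Section 5]. Theorem D uses gluings in the style of [L] and [KS], in the spirit of Schioppa's announcement.

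## 2. Standard facts

We use the following published results.

**(F1)** A PI space is covered, up to a null set, by charts of finite positive dimension in which Lipschitz functions are differentiable almost everywhere. The norm on $T_x^*X$ is $\|du_x\|=\operatorname{Lip}u(x)$ [C]. A $2$-PI space is infinitesimally Hilbertian if and only if this norm is Euclidean almost everywhere [C; G, Section 2.5]. This holds in particular in analytic dimension one.

**(F2)** In a PI space, if $u_j\to u$ locally uniformly with bounded Lipschitz constants, then $du_j\to du$ weak-* in $L^\infty(T^*X)$. This follows from the closedness of the differential [C, Section 4] and Mazur's lemma.

**(F3)** In a complete doubling space, it suffices to prove the Poincaré inequality for bounded Lipschitz $u$, with $\operatorname{Lip}u$ replaced by an arbitrary continuous upper gradient of $u$ [K, Theorem 2]. Tangents of $p$-PI spaces are $p$-PI spaces [K; HKST, Chapter 11].

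**(F4)** At almost every point $x$ of a PI space, along any sequence of rescalings converging to a tangent $Y$, the rescaled chart subconverges to a metric submersion $Y\to T_xX$. This is a $1$-Lipschitz map taking each closed ball onto the closed ball of the same radius about the image of its centre [CKS, Theorem 1.12].

**(F5)** A $2$-PI space is $p$-PI for some $p<2$ [KZ].

## 3. States and moves

Fix $E$ as in Theorem A, with norm $\|\cdot\|$ and closed unit ball $\mathbb B$. Choose a basis consisting of a relative interior point of a facet and $n-1$ short vectors parallel to that facet. In the resulting coordinates $(t,z)\in\mathbb R\times\mathbb R^{n-1}$,
$$\|(t,z)\|\ge|t|,\qquad \|(1,z)\|=1\quad\text{if }|z|_\infty\le2. \tag{1}$$
In Sections 3 and 4, the constants $C$ and those implicit in $\asymp$ depend only on $E$ and this basis.

A *state* is a tuple $S=(w,m,c,R)$ with $w>0$, $m,c\in\mathbb R^{n-1}$ and $R\in(0,\infty)^{n-1}$, such that
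$$|m_i-c_i|\le R_i/2,\qquad \max_iR_i\le2\min_iR_i.$$
Put
$$v_i=R_i^2-(m_i-c_i)^2,\qquad V=\sum_iv_i,\qquad h=\sum_iR_i.$$
Then $v_i\asymp V\asymp h^2$. Define a linear map and a norm by
$$\Lambda_S(t,z)=(t,\,tc+hz),\qquad N_S(b)=\|\Lambda_S^{-1}b\|.$$

Let $\nu_S$ be the product probability measure on $\prod_i\{c_i-R_i,c_i+R_i\}$ with mean $m$. Its coordinate variances are the $v_i$. With $Z=(1,\zeta)$ regarded as a column vector, set
$$A_S=w\int ZZ^T\,d\nu_S(\zeta)=w\begin{pmatrix}1&m^T\\ m&mm^T+\operatorname{diag}(v)\end{pmatrix},\qquad |b|_S=N_S^*(A_S^{-1}b),$$
where $N_S^*$ is the dual norm. We claim that
$$N_S(b)\le w|b|_S\le CN_S(b). \tag{2}$$
Write $b=A_S\xi=w\int(\xi\cdot Z)Z\,d\nu_S$. By (1), $N_S(Z)=1$ on the support of $\nu_S$, which gives the first inequality. For the second, write $\xi=(\xi_0,\xi')$. Since $|m-c|\le h$,
$$N_S^*(\xi)^2\asymp(\xi_0+\xi'\cdot c)^2+h^2|\xi'|^2\asymp(\xi_0+\xi'\cdot m)^2+\sum_iv_i\xi_i^2=\frac{\xi\cdot b}{w}\le\frac{N_S^*(\xi)N_S(b)}{w}.$$

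**Moves.** Call an index $i$ *admissible* if $R_i\ge\frac34\max_jR_j$. For an admissible $i$ and $|\theta|\le1/100$, put $\sigma_i=c_i+R_i$ and $q=\theta/(1+\theta)$. Define
$$w'=(1+\theta)w,\qquad m_i'=m_i+q(\sigma_i-m_i),\qquad v_i'=R_i^2-(m_i'-c_i)^2.$$
Let $c_i'$ be the point of $\big[m_i'-\sqrt{v_i'/3},\,m_i'+\sqrt{v_i'/3}\,\big]$ nearest to $c_i$, and set
$$R_i'=\sqrt{v_i'+(m_i'-c_i')^2}.$$
Leave the other coordinates unchanged. The result $S'$ depends continuously on $(S,\theta)$, and $S'=S$ when $\theta=0$.

For any index $i$, let $\nu_{S,i}$ be $\nu_S$ conditioned on $\zeta_i=\sigma_i$, and put $H_{S,i}=w\int ZZ^T\,d\nu_{S,i}$. The range of $H_{S,i}$ lies in the hyperplane $\{z_i=\sigma_it\}$.

**Lemma 1.** *The tuple $S'$ is a state, and:*

(i) *$0\le h-h'\le3|\theta|h$ and $|c'-c|_\infty\le2(h-h')$.*

(ii) *$\|\Lambda_S^{-1}\Lambda_{S'}-I\|\le6|\theta|$ and $N_S\le N_{S'}\le(1-6|\theta|)^{-1}N_S$.*

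(iii) *$|b+\theta H_{S,i}A_S^{-1}b|_{S'}\le|b|_S$ for every vector $b$.*

(iv) *$w'V'\le wV+\theta F_i(S)-\theta^2wV/(16n)$, where $F_i$ is a continuous function of $S$.*

*Proof.* Put $a=m_i-c_i$ and $\tilde a=m_i'-c_i=a+q(R_i-a)$. Then $|\tilde a|\le\frac12R_i(1+3|q|)$, so
$$v_i'\ge\tfrac34R_i^2(1-3|\theta|)>0.$$
If $|\tilde a|\le\sqrt{v_i'/3}$, then $c_i'=c_i$ and $R_i'=R_i$. Otherwise $R_i'=\sqrt{4v_i'/3}\ge(1-3|\theta|)R_i$, and
$$R_i-R_i'=\int_{\sqrt{v_i'/3}}^{|\tilde a|}\frac{s\,ds}{\sqrt{v_i'+s^2}}\ge\tfrac12|c_i'-c_i|.$$
This proves (i). By construction $|m_i'-c_i'|\le R_i'/2$. Admissibility gives $R_i'\ge\frac12\max_jR_j$. Hence $S'$ is a state.

For (ii), put $\lambda=h'/h$. By (i), $c'-c=(h-h')s$ for some $s$ with $|s|_\infty\le2$. Thus
$$\Lambda_S^{-1}\Lambda_{S'}(t,z)=\lambda(t,z)+(1-\lambda)\,t\,(1,s).$$
By (1), this operator has norm at most $1$ and is within $2(1-\lambda)\le6|\theta|$ of the identity. This gives (ii).

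For (iii), observe that $(\nu_S+\theta\nu_{S,i})/(1+\theta)$ is a product probability measure with means $m_j'$ and variances $v_j'$. Since $A_{S'}$ depends only on $w',m',v'$, we get $A_{S'}=A_S+\theta H_{S,i}$. The left side of (iii) therefore equals $N_{S'}^*(A_S^{-1}b)$, and $N_{S'}^*\le N_S^*$ by (ii).

Finally, expansion gives
$$w'V'=wV+\theta w\big(V-2a(R_i-a)\big)-\frac{\theta^2}{1+\theta}\,w(R_i-a)^2.$$
Admissibility gives $(R_i-a)^2\ge R_i^2/4\ge V/(8n)$, proving (iv). ∎

A *state field* is a continuous $\mathbb Z^n$-periodic map from $\mathbb R^n$ to the set of states. We also regard periodic objects as living on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$. Call a family of smooth, compactly supported vector fields on $\mathbb R^n$ *tame* if it is bounded in the $C^l$ norm for every $l$.

**Lemma 2.** *Let $S$ be a state field, $G$ a closed periodic Lebesgue-null set, $\mathcal K\subset C(\mathbb T^n)$ a relatively compact set, and $\mathcal F$ a tame family. Let $0<\varepsilon\le1/100$ and $\eta>0$. There is a state field $S'$, obtained at each point by a move with $|\theta|\le\varepsilon$, such that:*

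(a) *$S'=S$ on $G$.*

(b) *$\big|\int_{\mathbb T^n}f\,(w'-w)\,dx\big|\le\eta$ for all $f\in\mathcal K$.*

(c) *$\int_{\mathbb T^n}w'V'\,dx\le\big(1-\frac{\varepsilon^2}{100n}\big)\int_{\mathbb T^n}wV\,dx$.*

(d) *There is a tame family $\{b':b\in\mathcal F\}$ with*
$$\operatorname{div}b'=\operatorname{div}b,\qquad \operatorname{spt}b'\subset\operatorname{spt}b,\qquad \sup|b'|_{S'}\le\sup|b|_S+\eta.$$

*Proof.* Take a periodic grid of small cubes $Q$ with centres $x_Q$. All choices below are made periodically. Choose $i=i(Q)$ maximising $R_i(x_Q)$. If the grid is fine, this index is admissible throughout $Q$.

Put $\Pi_i(x)=H_{S(x),i}A_{S(x)}^{-1}$ and $\Pi_Q=\Pi_{i(Q)}(x_Q)$. Let $\xi_Q\neq0$ be the vector representing the functional $z_i-\sigma_i(x_Q)t$. The range of $\Pi_Q$ is orthogonal to $\xi_Q$.

Since $G$ is closed and null, there is a smooth periodic $\chi$, with $0\le\chi\le1$, that vanishes near $G$ and near the cube boundaries and satisfies
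$$\int_{\mathbb T^n}\chi^2wV\ge\tfrac12\int_{\mathbb T^n}wV.$$
For large $M$, define on $Q$
$$\phi(x)=M\xi_Q\cdot(x-x_Q),\qquad \theta=\varepsilon\chi\cos\phi,$$
and apply the move $(i(Q),\theta(x))$ at $x$. This gives a state field satisfying (a).

As $M\to\infty$, we have $\theta\to0$ and $\theta^2\to\varepsilon^2\chi^2/2$ weak-* in $L^\infty(\mathbb T^n)$. The first convergence is uniform on $\mathcal K$, so (b) holds for large $M$. Lemma 1(iv) gives
$$\limsup_{M\to\infty}\int w'V'\le\Big(1-\frac{\varepsilon^2}{64n}\Big)\int wV,$$
so (c) holds for large $M$.

For $b\in\mathcal F$, define on $Q$
$$g=\varepsilon\chi\Pi_Qb,\qquad \Omega=\frac{\sin\phi}{M|\xi_Q|^2}\big(g\xi_Q^T-\xi_Qg^T\big),\qquad b'_a=b_a+\sum_l\partial_l\Omega_{al}.$$
The matrix field $\Omega$ is smooth and antisymmetric, so $\operatorname{div}b'=\operatorname{div}b$. The map $b\mapsto b'$ is a linear differential operator with smooth periodic coefficients. It therefore preserves tameness and does not enlarge supports.

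Since $g\cdot\xi_Q=0$,
$$b'=b+\theta\Pi_Qb+O(1/M),$$
uniformly over $\mathcal F$ once the grid and $\chi$ are fixed. The $\Pi_i$ are uniformly continuous. Choosing first the grid fine and then $M$ large, we make $b'-(b+\theta\Pi_{i(Q)}(x)b)$ uniformly as small as we wish. The values of $S'$ lie in a compact set of states that is independent of these choices. Lemma 1(iii) now gives (d). ∎

## 4. The construction

Put $\varepsilon_k=\frac1{100}(k+1)^{-1/2}$, so that $\varepsilon_k\to0$ and $\sum\varepsilon_k^2=\infty$. Fix a dense sequence $f_0=1,f_1,\dots$ in $C(\mathbb T^n)$, and a smooth probability density $\rho$ supported in $\mathbb B$.

We construct state fields $S_k$, starting with a constant $S_0$. Write $\Lambda_k(x)$, $N_k(x;\cdot)$, $w_k$, $h_k$, $c_k$, $V_k$ for the associated objects. Let $d_k$ be the length metric of $N_k$, and let $\mu_k=w_k\,dx$.

Suppose that $S_0,\dots,S_k$ are given. Stage $k$ consists of the following choices. Sets and families with index $-1$ are empty.

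**Scales.** Put $r_0=\infty$. For $k\ge1$, choose $0<r_k\le\min(1,r_{k-1}/2)$ so small that
$$\|\Lambda_k(x')^{-1}\Lambda_k(x)-I\|\le\varepsilon_k,\qquad\Big|\frac{w_k(x')}{w_k(x)}-1\Big|\le\varepsilon_k\qquad\text{if }N_k(x;x'-x)\le\frac{r_k}{\varepsilon_k}. \tag{3}$$
For $k=0$ this holds trivially. If $k\ge1$, then for $x\in\mathbb R^n$ and finite $r\in(r_k,r_{k-1}]$ define
$$\Phi_{x,r}(y)=x+r\Lambda_{k-1}(x)y,\qquad \alpha(x,r)=r^nw_{k-1}(x)\det\Lambda_{k-1}(x).$$
For continuous $u$, put $u_{x,r}=\int u(\Phi_{x,r}y)\rho(y)\,dy$.

**Paths.** Put $\delta_k=2^{-k}\min(1,r_k)$. Choose a locally finite periodic set $P_k\supset P_{k-1}$ that is $\delta_k$-dense for $d_k$. Join each pair $a,a'\in P_k$ with $d_k(a,a')\le3$ by a polygonal path of $N_k$-length at most $d_k(a,a')+\delta_k$, making the choices periodically. Let $G_k$ be the union of these paths and $G_{k-1}$. There are finitely many paths modulo $\mathbb Z^n$, so $G_k$ is closed and Lebesgue-null.

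**Test functions.** Obtain $\mathcal K_k$ from $\mathcal K_{k-1}$ by adding $f_k$ and $h_k^2$. If $k\ge2$, also add the periodisations (sums over integer translates) of all functions
$$\alpha(x,r)^{-1}f\circ\Phi_{x,r}^{-1},$$
where $x\in\mathbb R^n$, $r_k<r\le r_{k-1}$, and $f$ is $1$-Lipschitz on $E$ with support in $k\mathbb B$. This family is bounded and equi-Lipschitz, so $\mathcal K_k$ is relatively compact.

**Vector fields.** Put $\mathcal F_0=\emptyset$. For $k\ge1$, consider all $x,x',r,r'$ with $r$ finite and
$$r_k<r\le r_{k-1},\qquad x'\in\Phi_{x,r}(2\mathbb B),\qquad r'\in\{r,2r\}. \tag{4}$$
The map $\Phi_{x',r'}$ is already defined, using $\Lambda_{k-1}$ or $\Lambda_{k-2}$. Let $T=\Phi_{x,r}^{-1}\circ\Phi_{x',r'}$. This affine map has $\|T(0)\|\le2$. By (3) and Lemma 1(ii), its linear part is within $1/2$ of $(r'/r)I$.

For $0\le s\le1$, the maps $T_s=(1-s)\mathrm{id}+sT$ and their inverses therefore have coefficients bounded by $C$. Set
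$$\beta(y)=\int_0^1\big((T-\mathrm{id})\rho\big)(T_s^{-1}y)\,|\det DT_s|^{-1}\,ds.$$
These fields form a tame family, are supported in $5\mathbb B$, and satisfy $\|\beta\|\le C$. Differentiating $\int(u\circ T_s)\rho$ in $s$ gives
$$\int\nabla u\cdot\beta=\int(u\circ T-u)\rho.$$
Define $b(\Phi_{x,r}y)=w_{k-1}(x)\Lambda_{k-1}(x)\beta(y)$. For every $u$ that is locally Lipschitz in the Euclidean sense, a change of variables gives
$$u_{x',r'}-u_{x,r}=\frac r{\alpha(x,r)}\int_{\mathbb R^n}\nabla u\cdot b. \tag{5}$$
By (3) and Lemma 1(ii), $N_k(b)\le Cw_k$ everywhere. Hence $\sup|b|_{S_k}\le C$ by (2).

Let $\mathcal F_k$ consist of these new fields and the corrected fields $b'$, $b\in\mathcal F_{k-1}$, produced at the previous stage. It is tame, since $r>r_k$ in (4).

**The next state.** Apply Lemma 2 to $S_k,G_k,\mathcal K_k,\mathcal F_k$, with $\varepsilon=\varepsilon_k$ and $\eta=2^{-k}$. Call the result $S_{k+1}$. This completes the induction.

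The errors $2^{-k}$ are summable. Thus, by Lemma 2(d) and (2), every field $b$ introduced at stage $k$ has successive corrections $b_j$, $j\ge k$, with
$$\operatorname{div}b_j=\operatorname{div}b,\qquad \operatorname{spt}b_j\subset\Phi_{x,r}(5\mathbb B),\qquad N_j(b_j)\le Cw_j. \tag{6}$$
The constant $C$ is independent of $b$, $k$ and $j$.

## 5. Proof of Theorem A

### The limit space

By Lemma 2(b), the measures $\mu_k$ have bounded mass on $\mathbb T^n$ and converge weakly to a periodic measure $\mu$. Moreover,
$$\Big|\int_{\mathbb T^n}f\,d(\mu-\mu_k)\Big|\le2^{1-k}\qquad(f\in\mathcal K_k). \tag{7}$$

By Lemma 1(ii), $d_k\le d_{k+1}\le(1-6\varepsilon_k)^{-1}d_k$. Define $d=\sup_kd_k$. We claim that
$$d_k\le d\le(1+15\delta_k)d_k+15\delta_k. \tag{8}$$
On $G_k$ we have $S_j=S_k$ for all $j\ge k$. Hence
$$d(a,a')\le d_k(a,a')+\delta_k\qquad\text{for }a,a'\in P_k\text{ with }d_k(a,a')\le3.$$
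Given $x$, choose $a_k\in P_k$ with $d_k(x,a_k)\le\delta_k$. Then $d_{k+1}(a_k,a_{k+1})\le2\delta_k+\delta_{k+1}$. Since $\delta_{k+1}\le\delta_k/2$, it follows that $d(a_k,a_{k+1})\le3\delta_k$. The points $a_l$ converge to $x$ in each $d_j$, so summation gives $d(x,a_k)\le6\delta_k$.

Consequently $d(x,y)\le d_k(x,y)+15\delta_k$ whenever $d_k(x,y)\le1$. Subdividing a $d_k$-geodesic gives (8).

By (8), $d$ is a proper metric inducing the usual topology. For any $x,y$, a subsequence of their $d_k$-midpoints converges to a point whose $d_j$-distances to $x$ and $y$ are at most $d(x,y)/2$ for every $j$. This point is a $d$-midpoint. Hence $d$ is geodesic.

From now on balls refer to $d$, and constants may depend on the constructed space.

### Tangents and doubling

Let $r_k<r\le r_{k-1}$, and abbreviate $\Phi=\Phi_{x,r}$ and $\varepsilon=\varepsilon_{k-1}$. By (3), on the convex set $\Phi(\varepsilon^{-1}\mathbb B)$ the norms $N_{k-1}$ lie between $1-\varepsilon$ and $1+\varepsilon$ times the norm at $x$. Measuring curves up to their first exit from this set gives
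$$B(x,Lr)\subset\Phi\big(\tfrac{L}{1-\varepsilon}\mathbb B\big)\qquad\text{for }L\le\tfrac1{4\varepsilon}. \tag{9}$$
In particular, $B(x,r)\subset\Phi_{x,r}(2\mathbb B)$ at every scale.

If $\|y\|,\|y'\|\le1/(4\varepsilon)$, a curve from $\Phi y$ to $\Phi y'$ that leaves this convex set is longer than the segment. Therefore
$$(1-\varepsilon)r\|y-y'\|\le d_{k-1}(\Phi y,\Phi y')\le(1+\varepsilon)r\|y-y'\|.$$
Also, (8) gives
$$d_{k-1}\le d\le\frac{1+15\delta_k}{1-6\varepsilon}\,d_{k-1}+15\cdot2^{-k}r.$$
Thus, as $r\to0$,
$$r^{-1}d(\Phi_{x,r}y,\Phi_{x,r}y')\longrightarrow\|y-y'\|, \tag{10}$$
uniformly in $x$ and locally uniformly in $y,y'$.

Let $f$ be a fixed compactly supported Lipschitz function on $E$. By (7), (3) and $|w_k/w_{k-1}-1|\le\varepsilon$,
$$\frac1{\alpha(x,r)}\int f\circ\Phi^{-1}\,d\mu=\int f(y)\frac{w_k(\Phi y)}{w_{k-1}(x)}\,dy+o(1)\longrightarrow\int f\,dy, \tag{11}$$
again uniformly in $x$.

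Statements (9)–(11) prove the pmGH convergence in part 3. A Euclidean ball of dimension at least two has no facet, so $E$ is not infinitesimally Hilbertian.

They also show that $\mu(B(x,Lr))/\alpha(x,r)\to L^n|\mathbb B|$, uniformly in $x$, for each fixed $L$. Hence there is $r_*>0$ such that, for $r\le r_*$,
$$\mu(B(x,2r))\asymp\mu(B(x,r))\asymp\alpha(x,r),\qquad \Phi_{x,r}(5\mathbb B)\subset B(x,Cr). \tag{12}$$

These estimates extend to $r\ge r_*$. Only finitely many stages are involved there, so $\alpha(x,r)\asymp r^n$. By (8), $d_0\le d\le16d_0+15$. Together with periodicity and the uniform lower bound for $\mu(B(x,r_*))$, this gives $\mu(B(x,r))\asymp r^n$. The inclusion follows from $d_0(x,\Phi_{x,r}y)\le r\|y\|$. Thus (12) holds at all scales, and $\mu$ is doubling.

For part 4, pass to a subsequence along which the scales tend to $0$, to a positive number, or to $\infty$. In the first case the limit is $E$. In the second it is a rescaled copy of $X$, by periodicity. In the third it is bi-Lipschitz to $\mathbb R^n$, because $d_0\le d\le16d_0+15$.

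### The Poincaré inequality

Let $u$ be bounded and $d$-Lipschitz, with a continuous upper gradient $g$. Fix $\eta>0$. Following the usual approximation argument from [C], put
$$u_j(x)=\inf_\gamma\Big\{u(\gamma(0))+\int_0^1(g+\eta)(\gamma)\,N_j(\gamma;\dot\gamma)\,ds\Big\},$$
where the infimum is over Euclidean Lipschitz curves with $\gamma(1)=x$. Then $\inf u\le u_j\le u_{j+1}\le u$. Each $u_j$ is locally Lipschitz in the Euclidean sense, and $N_j^*(\nabla u_j)\le g+\eta$ almost everywhere.

We check that $u_j\to u$ pointwise. Choose curves $\gamma_j$ within $1/j$ of the infimum at $x$. Their $d_0$-lengths are bounded, since $\eta>0$. After reparametrisation, a subsequence converges uniformly to a Lipschitz curve $\gamma$ ending at $x$. Lower semicontinuity for each fixed $N_l$, followed by monotone convergence, gives
$$\lim_ju_j(x)\ge u(\gamma(0))+\int_0^1(g+\eta)(\gamma)\,\sup_lN_l(\gamma;\dot\gamma)\,ds.$$
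In particular, $\gamma$ is absolutely continuous for $d$, with speed at most $\sup_lN_l(\gamma;\dot\gamma)$. The upper gradient inequality shows that the right side is at least $u(x)$.

Now let $x'\in B(x,r)$ and $r'\in\{r,2r\}$. By (9), these data satisfy (4) for some $k$. Apply (5) to $u_j$ and replace $b$ by $b_j$, which has the same divergence. By (6),
$$|(u_j)_{x',r'}-(u_j)_{x,r}|\le\frac{Cr}{\alpha(x,r)}\int_{\Phi_{x,r}(5\mathbb B)}(g+\eta)\,d\mu_j.$$
Let $j\to\infty$, using dominated convergence on the left and compactness of the domain on the right. Then let $\eta\to0$. By (12),
$$|u_{x',r'}-u_{x,r}|\le Cr\langle g\rangle_{B(x,Cr)}.$$

Since $u_{y,s}\to u(y)$ as $s\to0$, telescoping gives, for $y\in B(x,r)$,
$$|u(y)-u_{x,r}|\le Cr\langle g\rangle_{B(x,Cr)}+C\sum_{l\ge1}2^{-l}r\,\langle g\rangle_{B(y,C2^{-l}r)}.$$
By Fubini's theorem and doubling,
$$\int_{B(x,r)}\langle g\rangle_{B(y,s)}\,d\mu(y)\le C\int_{B(x,r+s)}g\,d\mu.$$
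Averaging over $y$ therefore yields
$$\big\langle|u-u_{x,r}|\big\rangle_{B(x,r)}\le Cr\langle g\rangle_{B(x,Cr)}.$$
By (F3), $X$ is a $1$-PI space. This proves part 1.

### The analytic dimension

The functions $h_k$ decrease to a limit $h_\infty$. Lemma 2(c) and $\sum\varepsilon_k^2=\infty$ give $\int_{\mathbb T^n}V_k\,d\mu_k\to0$. By (7),
$$\int_{\mathbb T^n}h_\infty^2\,d\mu\le\int_{\mathbb T^n}h_k^2\,d\mu\le C\int_{\mathbb T^n}V_k\,d\mu_k+2^{1-k}\longrightarrow0.$$
So $h_\infty=0$ at $\mu$-almost every point.

Fix such a point $x$. By Lemma 1(i), $c_k(x)$ converges to some $c_\infty$, with $|c_\infty-c_k(x)|_\infty\le2h_k(x)$. Write $y-x=(\Delta t,\Delta z)$. For fixed $k$ and $y$ close to $x$, we have $N_k(x;y-x)\le2d(x,y)$. Hence
$$|\Delta z-c_\infty\Delta t|\le Ch_k(x)N_k(x;y-x)\le Ch_k(x)\,d(x,y).$$
Since $h_k(x)\to0$, it follows that $\Delta z=c_\infty\Delta t+o(d(x,y))$. Also $|y-x|\le Cd(x,y)$. Thus every smooth function is differentiable at $x$ with respect to the single function $t$.

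Let $u$ be bounded and $L$-Lipschitz for $d$. The functions $\inf_y\{u(y)+Ld_k(\cdot,y)\}$ are $L$-Lipschitz for $d_k$, and converge uniformly to $u$ by (8). Since $N_k$ is continuous and periodic, sufficiently fine mollifications of them are $2L$-Lipschitz for $d_k$, and hence for $d$.

So $u$ is a uniform limit of smooth functions with bounded $d$-Lipschitz constants. Their Cheeger differentials are almost everywhere multiples of $dt$. By (F2), so is $du$. Truncation extends this to all Lipschitz $u$.

Finally, $\operatorname{Lip}t=1$ everywhere by (1) and (10). Thus $t$ is a global one-dimensional chart, and (F1) gives infinitesimal Hilbertianity. This proves part 2 and completes the proof of Theorem A. ∎

## 6. Proofs of Theorem B and Corollary C

We show that for almost every $x\in U$ and every normed tangent $E$ at $x$, there are $e\in E$, $\tau\in E^*$ and $C<\infty$ such that
$$\|e\|=\|\tau\|_*=\tau(e)=1,\qquad \|\xi-\tau\|_*^p\le C\big(1-\xi(e)\big)\quad\text{whenever }\|\xi\|_*\le1. \tag{13}$$

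This implies Theorem B. Suppose $p=1$. For $y\in\ker\tau$ with $\|y\|\le1/C$, and any $\|\xi\|_*\le1$,
$$\xi(e+y)=\xi(e)+(\xi-\tau)(y)\le1.$$
As $\tau(e+y)=1$, we get $\|e+y\|=1$. So the unit ball has a facet.

If $p\le2$, we may assume $p<2$ by (F5). In a Euclidean space, $1-\xi(e)=\frac12\|\xi-\tau\|_*^2$ for unit $\xi$. In dimension at least two this contradicts (13) as $\xi\to\tau$.

It remains to prove (13). Splitting $U$ into countably many pieces, assume that $U$ is bounded and that $\operatorname{Lip}t$ is bounded away from zero on $U$. For Lipschitz $f$, let $Df$ be its derivative with respect to $t$ on $U$, and set $Df=0$ elsewhere. The operator $D$ satisfies the Leibniz and chain rules, and $\operatorname{Lip}f=|Df|\operatorname{Lip}t$ almost everywhere on $U$.

**Step 1: $D$ is asymptotically divergence-free.** For almost every $x$,
$$\lim_{r\to0}\ \sup\big\{|\langle Df\rangle_{B(x,r)}|:\ f\text{ is }1\text{-Lipschitz},\ \operatorname{spt}f\subset B(x,r)\big\}=0. \tag{14}$$
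Otherwise there are $\eta>0$ and a bounded set of positive outer measure, each point of which is the centre of arbitrarily small balls $B$ carrying such a function with $\int Df\,d\mu\ge\eta\mu(B)$.

By the $5r$-covering lemma and doubling, for each $j$ we can choose finitely many disjoint such balls, with radii less than $1/j$ and total measure bounded below independently of $j$. The sum $f_j$ of the corresponding functions is $2$-Lipschitz. It tends uniformly to zero, since PI spaces are connected. But $\int_UDf_j\,d\mu$ is bounded away from zero, contradicting (F2).

**Step 2: blowing up $D$.** Fix a density point $x$ of $U$ that is a Lebesgue point of $\operatorname{Lip}t$ and at which (14) and (F4) hold. Multiply $t$ by a constant so that $\operatorname{Lip}t(x)=1$. Suppose that
$$X_j=(X,d/s_j,\mathfrak m_j,x)\to E,\qquad \mathfrak m_j=\mu/\mu(B(x,s_j)),\qquad s_j\to0.$$
Put $D_j=s_jD$ and $t_j=(t-t(x))/s_j$. By (F4), along a subsequence $t_j$ converges to a $1$-Lipschitz function $\hat t$ on $E$.

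Realise the convergence in a common metric space. An *approximation* of a Lipschitz function $f$ on $E$ is a uniformly Lipschitz sequence $f_j$ on $X_j$ converging locally uniformly to $f$. By McShane extension, every $f$ has an approximation with the same Lipschitz constant.

For each compactly supported Lipschitz $\chi$, fix an approximation $\chi_j$ with uniformly bounded supports. By (14), $\int D_j(\chi_jf_j)\,d\mathfrak m_j\to0$. The Leibniz rule then gives
$$\limsup_j\Big|\int\chi_j\,D_jf_j\,d\mathfrak m_j\Big|\le C_\chi\sup_E|f|. \tag{15}$$

Choose, coordinate by coordinate, an approximation $y_j:X_j\to E$ of the identity. Along a further subsequence,
$$(D_jy_j)\,\mathfrak m_j\rightharpoonup\mathbf e(y)\,dy$$
for some $\mathbf e\in L^\infty(E;E)$, where $dy$ is the normalised Haar measure. If $f$ is Lipschitz and $C^1$, the chain rule gives
$$(D_jf_j)\,\mathfrak m_j\rightharpoonup df(\mathbf e)\,dy \tag{16}$$
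for $f_j=f\circ y_j$. Applying (15) to differences shows that (16) holds for every approximation of $f$.

Next apply (15) to $t_j-f\circ y_j$, where $f$ is a mollification of $\hat t$. Since $D_jt_j=\mathbf 1_U$, we obtain
$$\Big|\int\chi\,\big(1-df(\mathbf e)\big)\,dy\Big|\le C_\chi\sup|\hat t-f|.$$
Letting the mollification scale tend to zero gives $d\hat t(\mathbf e)=1$ almost everywhere.

Choose a Lebesgue point $y_0$ of $\mathbf e$ at which $\hat t$ is differentiable and this identity holds. Put $e=\mathbf e(y_0)$ and $\tau=d\hat t_{y_0}$. Then $\|\tau\|_*\le1$ and $\tau(e)=1$.

**Step 3: applying the Poincaré inequality.** Let $\|\xi\|_*\le1$, and let $f_j$ be a $1$-Lipschitz approximation of $\xi$. Write $\ell=\operatorname{Lip}t$. Almost everywhere on $U$ we have $|\ell D_jf_j|\le1$. Hence, in $X_j$,
$$\operatorname{Lip}(t_j-f_j)=|\ell-\ell D_jf_j|\le1-D_jf_j+C|\ell-1|.$$
The left side is uniformly bounded on all of $X_j$, so its $p$-th power is at most a constant times itself. By the choice of $x$, the contributions of $|\ell-1|$ and of $X\setminus U$ vanish in the limit.

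Passing to the limit in the Poincaré inequality and using (16), we obtain, for every ball $B\subset E$ of radius $s$,
$$\big\langle|\hat t-\xi-\langle\hat t-\xi\rangle_B|\big\rangle_B\le Cs\,\big\langle1-\xi(\mathbf e)\big\rangle_{\lambda B}^{1/p},$$
with $C$ independent of $\xi$. Centre $B$ at $y_0$, divide by $s$ and let $s\to0$. This gives the inequality in (13).

That inequality implies $\xi(e)\le1$ for all $\|\xi\|_*\le1$, so $\|e\|\le1$. Since $\tau(e)=1$, both $e$ and $\tau$ have norm one. This proves (13) and Theorem B. ∎

**Proof of Corollary C.** Part (a) follows from Theorems A and B.

A normed plane fails to be strictly convex exactly when its unit ball has a facet. So sufficiency in (b) follows from Theorem A and the example of the Euclidean plane.

Conversely, suppose a normed plane $E$ occurs in an infinitesimally Hilbertian $1$-PI space. Choose a point $x$ with tangent $E$ outside the exceptional sets of (F1), (F4) and Theorem B. There is a metric submersion $E\to T_xX$, so $\dim T_xX\in\{1,2\}$. In dimension one, Theorem B gives a facet. In dimension two, the derivative of the submersion at a point of differentiability maps the unit ball of $E$ onto that of $T_xX$. It is therefore a linear isometry, and $E$ is Euclidean by (F1). ∎

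## 7. Proof of Theorem D

The notation in this section is independent of the previous construction.

### The space

Put $M_k=2^{k+3}$, $\ell_0=1$ and $\ell_k=\ell_{k-1}/M_k$. Let
$$Y=[0,1]\times\prod_{k\ge1}\{0,\dots,M_k-1\},$$
with the product of Lebesgue measure and the uniform probability measures. A *level-$k$ gluing* identifies $(t,\omega)$ with the point obtained by increasing $\omega_k$ by one, in either of these cases:

- $t\in\ell_k(\mathbb Z+\frac14)$ and $\omega_k$ is even;
- $t\in\ell_k(\mathbb Z+\frac34)$, $\omega_k$ is odd, and $\omega_k<M_k-1$.

The level-$k$ times are the odd multiples of $\ell_k/4$. Each time therefore has at most one level, and distinct times of level at most $k$ are at least $\ell_k/4$ apart.

Keeping the first $k$ digits and making the gluings of level at most $k$ gives a finite connected metric graph. Let $d_k$ be its path metric, pulled back to $Y$. Paths project to the preceding graph and lift to the next one without increasing length. Changing $\omega_{k+1}$ by one at fixed $t$ costs at most $2\ell_{k+1}$. Hence
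$$d_k\le d_{k+1}\le d_k+2\ell_k.$$
The limit $d$ satisfies $d_k\le d\le d_k+3\ell_k$.

Let $X$ be the metric quotient of $(Y,d)$, with the image measure $\mu$. It is compact, and it is geodesic as a Gromov–Hausdorff limit of the graphs. The quotient map is injective away from the countably many gluing times, so we may identify integrals on $X$ and on $Y$. The function $t$ is $1$-Lipschitz, and horizontal segments are isometrically embedded.

### Ahlfors regularity

A *level-$k$ cell* is obtained by fixing $\omega_1,\dots,\omega_k$ and restricting $t$ to an interval $[a\ell_k,(a+1)\ell_k]$ with $a\in\mathbb Z$. It has measure $\ell_k^2$.

A *level-$k$ rectangle* $W$ is a block of such cells with a fixed prefix $\omega_1,\dots,\omega_{k-1}$, using $a$ consecutive time intervals and $b$ consecutive values of $\omega_k$. Its *size* is $s(W)=\ell_k\max(a,b)$. Its diameter is at most $Cs(W)$.

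Let $x=(t,\omega)$ and $\ell_k\le100r<\ell_{k-1}$. Let $I$ be the union of the level-$k$ time intervals meeting $[t-r,t+r]$. Then $|I|\le2r+2\ell_k<\ell_{k-1}/4$, so $I$ contains at most one gluing time of level less than $k$.

Let $W$ be the rectangle over $I$ with the prefix of $x$, and with $k$-th digit within $2r/\ell_k+1$ of $\omega_k$. Let $W'$ be its copy under the lower-level gluing in $I$, if there is one, and let $W'=W$ otherwise.

Level-$k$ times are $\ell_k/2$ apart. So a path of length less than $r$ in the $k$-th graph changes the $k$-th digit by at most $2r/\ell_k+1$. Consequently
$$B(x,r)\subset W\cup W'\subset B(x,Cr),\qquad s(W)\asymp r,\qquad \mu(W)=\mu(W')\asymp r^2. \tag{17}$$
For $1/100\le r\le\operatorname{diam}X$, the same holds with $W=W'=Y$. Thus $X$ is Ahlfors $2$-regular.

### Poincaré inequality and Hilbertianity

Let $u$ be Lipschitz, and put $g=|\partial_tu|\le\operatorname{Lip}u$. Suppose $Q,Q'$ are adjacent cells in a level-$k$ rectangle $W$. For each choice of the digits after the $k$-th, the corresponding horizontal segments of $Q$ and $Q'$ meet in $X$. Therefore
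$$|\langle u\rangle_Q-\langle u\rangle_{Q'}|\le\ell_k\big(\langle g\rangle_Q+\langle g\rangle_{Q'}\big).$$
Let $u_k$ be obtained by averaging $u$ on the level-$k$ cells. The discrete Poincaré inequality on a rectangular grid gives
$$\int_W|u_k-\langle u\rangle_W|\,d\mu\le Cs(W)\int_Wg\,d\mu.$$

Each level-$j$ cell is a level-$(j+1)$ rectangle of size $\ell_j$. The same estimate thus gives $\int_W|u_{j+1}-u_j|\le C\ell_j\int_Wg$ for $j\ge k$. Since $u_j\to u$, summation yields
$$\int_W|u-\langle u\rangle_W|\,d\mu\le Cs(W)\int_Wg\,d\mu.$$
For the rectangles in (17), corresponding horizontal segments also meet, so
$$|\langle u\rangle_W-\langle u\rangle_{W'}|\le|I|\big(\langle g\rangle_W+\langle g\rangle_{W'}\big).$$
We conclude that
$$\big\langle|u-\langle u\rangle_{B(x,r)}|\big\rangle_{B(x,r)}\le Cr\,\big\langle|\partial_tu|\big\rangle_{B(x,Cr)}. \tag{18}$$
In particular, $X$ is a $1$-PI space.

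At a Lebesgue point $x$ of $\partial_tu$, apply (18) to $u-\partial_tu(x)\,t$. This Lipschitz function has mean oscillation $o(r)$ on $B(x,r)$. By doubling, its oscillation on $B(x,r/2)$ is also $o(r)$. Thus $u$ is differentiable at $x$ with respect to $t$. Hence $X$ has analytic dimension one and is infinitesimally Hilbertian.

### The tangents

Consider any tangent at any point $x$, obtained along scales $r_i\to0$. After passing to a subsequence, there are indices $k=k(i)$ and a constant $c\in(0,1]$ with
$$\ell_k/r_i\to0,\qquad \ell_{k-1}\ge cr_i.$$
Indeed, choose $j$ with $\ell_j\le r_i<\ell_{j-1}$. Take $k=j$ if $\ell_j/r_i\to0$. Otherwise pass to a subsequence on which this ratio is bounded below, and take $k=j+1$.

Put $s=cr_i/100$ and $z=\ell_k\omega_k/2$. By changing only $t$ and $\omega_k$, we find a point $x_i'$ within distance $Cs$ of $x$ whose coordinates satisfy
$$\operatorname{dist}\big(t',\tfrac14\ell_{k-1}\mathbb Z\big)\ge3s,\qquad 3s\le z'\le\tfrac12\ell_{k-1}-3s.$$
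The prefix is constant on $B(x_i',2s)$. We claim that for points with this prefix and with $\|(t,z)-(t',z')\|_\infty\le s+\ell_k$,
$$d=\max(|\Delta t|,|\Delta z|)+O(\ell_k). \tag{19}$$

The lower bound follows from the spacing $\ell_k/2$ of the level-$k$ times. For the upper bound, note that after an initial delay $O(\ell_k)$, a path moving in either time direction can increase $\omega_k$ at every level-$k$ time. It can likewise decrease $\omega_k$ at every such time. It therefore follows any of the directions $(\pm1,\pm1)$ in the $(t,z)$-plane at unit speed, up to an error $O(\ell_k)$.

Any two of our points are joined in the plane by two such diagonal segments, of total $\ell^\infty$-length $\max(|\Delta t|,|\Delta z|)$. These segments stay within distance $2s+O(\ell_k)$ of $(t',z')$. Together with $d\le d_k+3\ell_k$, this proves (19).

It follows that $(t,z)$ maps $B(x_i',s)$, with additive distortion $O(\ell_k)$, onto a set within Hausdorff distance $O(\ell_k)$ of an $\ell^\infty$-ball of radius $s$. Since $\ell_k/r_i\to0$, the tangent contains an open ball isometric to an open ball of $(\mathbb R^2,\|\cdot\|_\infty)$.

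The tangent is a PI space by (F3), so this ball has positive measure. Extend its two coordinates to Lipschitz functions $f_1,f_2$ on the tangent. Throughout the ball,
$$\operatorname{Lip}f_1=\operatorname{Lip}f_2=1,\qquad \operatorname{Lip}(f_1+f_2)=\operatorname{Lip}(f_1-f_2)=2.$$
The parallelogram identity fails on a set of positive measure. By (F1), the tangent is not infinitesimally Hilbertian. ∎
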